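\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hA}{\widehat A_5}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title[Group actions on the $5$--disk and the $4$--sphere]{Fixed points and linear models for group actions\\ on the $5$--disk and the $4$--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
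We prove that every smooth or locally linear action of a compact Lie group on a compact contractible manifold of dimension at most five has a fixed point. Hence six is the least dimension of a disk with a fixed-point-free action. The proof follows a one-dimensional moduli space of flat singular $SU(2)$ connections. It also shows that every action of the icosahedral group on a homotopy $4$--sphere has the fixed sets of a linear action.
\end{abstract}

\keywords{Group actions, fixed points, $5$--disk, $4$--sphere, representation varieties}
\maketitle

\section*{Introduction}

How far can a group action on a standard manifold of low dimension depart from the linear models? For smooth actions of cyclic groups of odd order on $\#^n\mathbb CP^2$, Hambleton and Tanase \cite{HT}, building on \cite{HL}, showed that the singular set, the isotropy representations and the action on homology are those of an equivariant connected sum of linear actions. (See \cite{Ba} for a recent refinement in the case of prime order.) They read the model off a five-dimensional filling, the instanton moduli space, and assemble it along a tree whose root is fixed by the whole group. For the round $4$--sphere this filling is a $5$--disk. The search for a root for a general group thus leads to a classical problem:
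\begin{center}
\emph{Must a finite group acting on the $5$--disk have a fixed point?}
\end{center}

Floyd and Richardson \cite{FR} found in 1959 that the icosahedral group $A_5$ acts without fixed points on a disk of high dimension, and Oliver \cite{Ol} determined all the finite groups which do so. There is a smooth action of $A_5$ on $S^6$ with exactly one fixed point \cite{Mo,BM}, and removing a ball around this point gives a fixed-point-free action on $D^6$. On disks of dimension at most four there is always a fixed point: see Buchdahl, Kwasik and Schultz \cite{BKS}, and the account of Belegradek and Ghomi \cite{BG}, who record the five-dimensional case as unknown. We settle the remaining dimension.

\begin{thma}
Every locally linear action, and in particular every smooth action, of a compact Lie group on a compact contractible manifold of dimension at most five has a fixed point. Consequently, $D^n$ admits a smooth fixed-point-free action of a compact Lie group if and only if $n\geq 6$.
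\end{thma}

No argument based on homology alone can prove this. The group $A_5$ acts on the Poincar\'e homology sphere with one fixed point. If $\Sigma_0$ is the complement of an invariant open ball around that point, then $\Sigma_0\times D^2$ is a compact acyclic $5$--manifold on which $A_5$ has no fixed point, although all its proper subgroups do. The fundamental group of this example is a subgroup of $SU(2)$. We deduce Theorem A by showing that something similar always happens.

\begin{thmb}
Let $W$ be a compact $\Z$--acyclic manifold of dimension at most five. If a compact Lie group acts locally linearly on $W$ without a fixed point, then there is a non-trivial homomorphism $\pi_1(W)\to SU(2)$.
\end{thmb}

The same method bears on the rigidity question of \cite{HT}, for $n=0$ and for groups which are not solvable.

\begin{thmc}
Let a finite group $G$ act locally linearly on a homotopy $4$--sphere $X$, preserving the orientation.
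\begin{enumerate}
\item If every solvable subgroup has a fixed point, then so does $G$, and $X$ is equivariantly homotopy equivalent to a linear action on $S^4$.
\item If $G=A_5$, then there is a linear action on $S^4$ such that $X^H$ is homeomorphic to $(S^4)^H$ for every subgroup $H\neq1$.
\end{enumerate}
\end{thmc}

Both parts fail for the homology sphere $\partial(\Sigma_0\times D^2)$.

The essential case of Theorem B is $G=A_5$. If there is no fixed point, the singular set contains a piece $Y$ of codimension two which is disjoint from the fixed set of a dihedral subgroup. The inclusion $A_5\subset SO(3)$ defines a flat connection on the quotient orbifold, and we let its holonomy around $Y$ vary. A homology calculation shows that the resulting moduli space is a smooth curve near the initial point. Since it is a compact real algebraic set, the curve has to close up, so the holonomy returns to its initial value at a second point. This second flat connection gives the representation of $\pi_1(W)$.

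The idea of detecting a fundamental group by a second representation of an orbifold group comes from the work of Sadofschi Costa \cite{SC1,SC2} and Piterman and Sadofschi Costa \cite{PS}, who proved that finite groups acting on finite contractible $2$--complexes have fixed points. They use a degree argument in the manner of Gerstenhaber and Rothaus \cite{GR}. Their theorem is false for $3$--complexes \cite{FR}, and here the presence of a codimension two stratum replaces the bound on the dimension of the cells. Varying cone angles in a real algebraic set of $SU(2)$ representations is a tool from the proof of the orbifold theorem \cite{BLP}. Our treatment of normal subgroups is in the spirit of \cite{BKS,GMZ}.

\begin{rem}
Theorem A implies that a finite group $G$ of polynomial automorphisms of $\R^n$, $n\leq5$, has a fixed point. Indeed, the proper invariant polynomial $\sum_g|gx|^2$ has finitely many critical values, so its large sublevel sets are compact contractible $G$--manifolds. We do not settle the corresponding problem for arbitrary actions on $\R^4$, raised in \cite{Ed}: our proof needs compactness to make a certain group finitely generated.
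\end{rem}

\section{The linear models}

\subsection{Conventions}
Actions are locally linear (locally smooth in the sense of \cite[Chapter IV]{Br}) and, unless they arise by restriction to a fixed set, effective. Thus an interior point $x$ has a $G_x$--invariant neighbourhood equivalent to a faithful orthogonal representation, the \emph{isotropy representation}. At a boundary point the model is $V\times[0,\infty)$, and the isotropy representation is $V\oplus\R$. Each fixed set $M^H$ is a locally flat submanifold with boundary $M^H\cap\partial M$.

Throughout, $W$ is a compact $\Z$--acyclic $5$--manifold and $X$ is an integral homology $4$--sphere. Note that $\partial W$ is such a sphere, and that a group acting on $W$ acts effectively on it. Homology has real coefficients unless others are shown.

We use Smith theory freely \cite[Chapter III]{Br}. A \emph{small disk} is a disk of dimension $0$, $1$ or $2$. Actions of compact groups on disks and spheres of dimension at most two are conjugate to orthogonal actions (see \cite{Ko}). In particular, a compact group acting on a small disk has a fixed point. Moreover a non-abelian finite simple group, or a connected semisimple group, can only act trivially on a small disk or on a sphere of dimension at most one. We also need the following result.

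\begin{theorem}[Mecchia--Zimmermann {\cite[Theorem 1]{MZ}}; see also {\cite[Theorem 2]{GMZ}}]\label{thm:simple}
A non-abelian finite simple group which acts locally linearly and effectively on a homology $4$--sphere is isomorphic to $A_5$ or $A_6$.
\end{theorem}

\begin{lemma}\label{lem:smith}
Let $P\neq1$ be a $p$--group acting on $W$ and preserving the orientation.
\begin{enumerate}
\item Either $W^P$ is a small disk, or $P$ is cyclic and $W^P$ is an orientable $\R$--acyclic $3$--manifold with boundary $S^2$.
\item If $P$ is the quaternion group $Q_8$, then the fixed set of its central involution is an arc.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact manifold $W^P$ is $\Z/p$--acyclic, hence connected and $\R$--acyclic. The isotropy representation embeds $P$ in $SO(5)$, so $\dim W^P\leq3$, and the dimension is odd when $p$ is odd. If it is at most two, then $W^P$ is a disk. If it is three, then $P\subset SO(2)$ is cyclic. The boundary $(\partial W)^P$ is then non-empty, since $\chi(W^P)=1$, and it is a $\Z/p$--homology sphere. So it is $S^2$. As $H_3(W^P,\partial W^P)\cong H_2(S^2)\neq0$, the manifold $W^P$ is orientable.

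For (ii), a faithful $5$--dimensional representation of $Q_8$ is the sum of the quaternions and a line. So the central involution has a one-dimensional fixed set, which is $\Z/2$--acyclic.
\end{proof}

\subsection{The icosahedral group}
Up to conjugacy, the non-trivial proper subgroups of $A_5$ are the cyclic groups $C_2$, $C_3$, $C_5$, the dihedral groups $D_2$, $D_3$, $D_5$ of orders $4$, $6$, $10$, and $A_4$. We choose $D_2$ and $C_3$ inside $A_4$, and let $D_p$ be the normalizer of $C_p$ for $p=3,5$. The groups $A_4$, $D_3$ and $D_5$ are maximal and self-normalizing. If $s\in D_3$ is an involution, then the subgroups containing $C_3$ are
\begin{equation}\label{eq:over}
C_3,\quad D_3,\quad A_4,\quad sA_4s^{-1},\quad A_5 .
\end{equation}

The non-trivial irreducible real representations are $V_3$, $V_3'$, $V_4$ and $V_5$, where the subscript is the dimension. The faithful representations of dimension five have fixed subspaces of the following dimensions.
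\[
\begin{array}{l|cccccccc}
 & C_2&C_3&C_5&D_2&D_3&D_5&A_4&A_5\\ \hline
V_3\oplus\R^2,\ V_3'\oplus\R^2&3&3&3&2&2&2&2&2\\
V_4\oplus\R&3&3&1&2&2&1&2&1\\
V_5&3&1&1&2&1&1&0&0
\end{array}
\]
The restriction of $V_3$ to $A_4$ is the unique $3$--dimensional irreducible representation of $A_4$, and it is absolutely irreducible.

Embed $A_5$ in $SO(3)$ by $V_3$, and let $\hA\subset SU(2)$ be its preimage. The adjoint action on $\g=\mathfrak{su}(2)$ is then $V_3$. There are exactly two conjugacy classes of non-trivial homomorphisms $\hA\to SU(2)$, and their characters differ on every element of order five.

\section{Moduli of representations}

\subsection{A closed curve of representations}
We begin with a statement about abstract groups. The first half of its proof is the usual obstruction theory for deformations of homomorphisms (compare \cite{NR}).

\begin{proposition}\label{prop:circle}
Let $\Pi$ be a finitely generated group, and let $\rho_0\colon\Pi\to SU(2)$ be a homomorphism whose restriction to a finite subgroup $F$ is irreducible. Let $\Pi$ act on $\g$ through $\rho_0$, and suppose that
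\[
\dim H^1(\Pi;\g)=1,\qquad H^2(\Pi;\g)=0 .
\]
Then $\rho_0$ belongs to a smooth family of homomorphisms $\rho_z\colon \Pi\to SU(2)$, $z\in\R/\Z$, such that
\begin{enumerate}
\item $\rho_z|_F=\rho_0|_F$ for all $z$, and $\rho_z\neq\rho_0$ for $z\neq0$;
\item the cocycle $u=\bigl(\frac{d}{dz}\rho_z\bigr)\rho_0^{-1}$ at $z=0$ is non-zero in $H^1(\Pi;\g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $SU(2)$ as the real algebraic group of unit quaternions. For a commutative $\R$--algebra $R$, let $Z(R)$ be the set of homomorphisms $\Pi\to SU(2)(R)$ which agree with $\rho_0$ on $F$. A choice of $N$ generators makes $Z$ a closed subscheme of $SU(2)^N$. So $Z$ is affine of finite type, and $Z(\R)$ is compact.

The Zariski tangent space of $Z$ at $\rho_0$ consists of the cocycles $\Pi\to\g$ which vanish on $F$. We have $H^0(F;\g)=0$ by irreducibility and $H^1(F;\g)=0$ by finiteness, so each class in $H^1(\Pi;\g)$ contains exactly one such cocycle. The tangent space is therefore a line.

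Put $R_j=\R[t]/(t^{j+1})$. The map $SU(2)(R_j)\to SU(2)(R_{j-1})$ is onto, with kernel $\g$. A point of $Z(R_{j-1})$ lying over $\rho_0$ lifts to a homomorphism $\Pi\to SU(2)(R_j)$, since the obstruction lies in $H^2(\Pi;\g)$. On $F$ this lift differs from $\rho_0$ by a cocycle, which is a coboundary. After conjugating by an element of the kernel we obtain a point of $Z(R_j)$. Hence a non-zero tangent vector extends to a point of $Z(\R[[t]])$. The complete local ring of $Z$ at $\rho_0$ thus maps onto $\R[[t]]$. It is also a quotient of a power series ring in one variable, so this map is an isomorphism.

It follows that $\rho_0$ is a smooth point of $Z$, lying on a unique irreducible component $Z_1$, which is a curve. The normalization $\widetilde Z$ of $Z_1$ is a smooth affine curve, and $\widetilde Z\to Z$ is finite and is an isomorphism over a neighbourhood of $\rho_0$. The coordinate functions of $\widetilde Z$ are integral over the coordinate ring of $Z$, so they are bounded on $\widetilde Z(\R)$. Therefore $\widetilde Z(\R)$ is a compact $1$--manifold without boundary. The required family is the circle through the unique point above $\rho_0$.
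\end{proof}

\subsection{Varying the holonomy}
We apply this to the fundamental group of a quotient orbifold.

\begin{proposition}\label{prop:second}
Let $A_5$ act on a connected manifold $U$ with finitely generated fundamental group, and let $\{k,l\}=\{3,5\}$. Let $\mu\subset U$ be a circle which is invariant under $C_k$ and is rotated freely by it. Suppose that
\begin{enumerate}
\item $H_2(U)=0$ and $\dim\Hom_{A_5}(H_1(U),V_3)=1$;
\item the translates of $\mu$ span $H_1(U)$;
\item $D_l$ has a fixed point in $U$.
\end{enumerate}
Then there is a non-trivial homomorphism $\pi_1(U)\to SU(2)$ which kills every translate of $\mu$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the group of pairs $(g,f)$, where $g\in\hA$ and $f$ is a lift to the universal cover $\widetilde U$ of the action of $g$ on $U$. There is an exact sequence
\[
1\longrightarrow\pi_1(U)\longrightarrow\Pi\stackrel{\rho_0}{\longrightarrow}\hA\longrightarrow1,
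\]
so $\Pi$ is finitely generated. We regard $\rho_0$ as a map to $SU(2)$. The stabilizer of a point of $\widetilde U$ above a $D_l$--fixed point contains a finite group $F$ which $\rho_0$ maps isomorphically onto the preimage of $D_l$. This preimage is non-abelian, so $\rho_0|_F$ is irreducible.

Since $\hA$ is finite, restriction gives
\[
H^j(\Pi;\g)\cong\Hom_{A_5}\bigl(H_j(\pi_1(U)),V_3\bigr).
\]
The group $H_2(\pi_1(U))$ is a quotient of $H_2(U)$. By (i), Proposition \ref{prop:circle} applies, and gives a family $\rho_z$ with tangent cocycle $u$. The restriction of $u$ to $\pi_1(U)$ is a non-zero equivariant homomorphism to $V_3$. By (ii), $u(\mu)\neq0$.

Let $c\in\hA$ be the element of order $k$ which advances $\mu$ by $1/k$ of a turn. Lift $\mu$ to a path $\tilde\mu\colon\R\to\widetilde U$, and let $m=(c,f)\in\Pi$, where $f\tilde\mu(t)=\tilde\mu(t+1/k)$. Then
\[
\rho_0(m)=c,\qquad m^k=\mu\in\pi_1(U).
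\]
For $z$ near $0$, write the eigenvalues of $\rho_z(m)$ as $e^{\pm i\theta(z)}$, with $\theta$ smooth and $0<\theta<\pi$. The eigenvalues of $\rho_z(\mu)$ are then $e^{\pm ik(\theta(z)-\theta(0))}$. If $\theta'(0)$ were zero, we would have $\rho_z(\mu)=1+O(z^2)$, contrary to $u(\mu)\neq0$. So the function $z\mapsto\tr\rho_z(m)$ on the circle $\R/\Z$ has non-zero derivative at $0$. It must therefore take the value $\tr c$ again, at some $z\neq0$.

For this $z$, the element $\rho_z(m)$ is conjugate to $c$. Hence $\rho_z$ kills $\mu=m^k$, together with all its conjugates in $\Pi$, and these represent the translates of $\mu$.

It remains to see that $\rho_z$ is non-trivial on $\pi_1(U)$. Otherwise it is a representation of $\hA$ which agrees with the inclusion on the preimage of $D_l$ and has the same trace on $c$. One of $k$ and $l$ is five, so $\rho_z$ is conjugate to $\rho_0$. The conjugating element centralizes the irreducible group $\rho_0(F)$, so it is $\pm1$. This gives $\rho_z=\rho_0$, contradicting Proposition \ref{prop:circle}(i).
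\end{proof}

\subsection{Meridians}
Let $Y$ be a closed subset of a compact connected manifold $M$. We call $Y$ \emph{tame} if, near each point of $Y$, the pair $(M,Y)$ is homeomorphic to
\[
(\R^2,0)\times E\qquad\text{or}\qquad(\R^3,\text{finitely many rays from }0)\times E,
\]
where $E$ is a Euclidean space or half-space. A \emph{meridian} is a small circle linking $Y$ once in a neighbourhood of the first kind. The next lemma is clear for polyhedra, and we include a proof to cover locally linear actions.

\begin{lemma}\label{lem:tame}
If $Y$ is tame, then $U=M\setminus Y$ is connected, $\pi_1(U)$ is finitely generated, and $\pi_1(M)$ is the quotient of $\pi_1(U)$ by the normal closure of the meridians.
\end{lemma}

\begin{proof}
Every point of $M$ has arbitrarily small contractible neighbourhoods $O$ such that $O\setminus Y$ is connected and dense in $O$, with fundamental group generated by finitely many meridians. Call these \emph{charts}. Their existence shows that $U$ is connected.

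Cover $M$ by finitely many charts $O_i$, so small that any two which meet lie in a common chart $O_{ij}$. Choose $x_i\in O_i\setminus Y$. Every loop in $U$ based at $x_1$ is homotopic to a product of paths, each running from some $x_i$ to some $x_j$ inside $O_{ij}\setminus Y$. So $\pi_1(U)$ is finitely generated.

A covering space of $U$ with trivial monodromy around all meridians is trivial over each $O\setminus Y$, and so extends uniquely over $M$. This gives the last assertion.
\end{proof}

\section{The singular set of an icosahedral action}

In this section $A_5$ acts on $M$, where $M$ is either $W$ or $X$. In the first case we put $X=\partial W$. The action preserves the orientation. We assume that
\begin{equation}\tag{$*$}
\text{every homomorphism $\pi_1(M)\to SU(2)$ is trivial.}
\end{equation}

\subsection{Fixed sets of the dihedral subgroups}

\begin{lemma}\label{lem:dihedral}
\begin{enumerate}
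\item If $M=W$, then $M^{D_2}$ is a $2$--disk. If $M=X$, then $M^{D_2}$ is a circle and each involution fixes a $2$--sphere. In both cases the normal representation of $D_2$ is the sum of its three non-trivial characters.
\item The groups $D_3$ and $D_5$ have fixed points in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The three involutions of $D_2$ are conjugate, so their fixed sets have the same dimension $d$. Put $r=\dim M^{D_2}$, with $r=-1$ for the empty set. Then
\[
\dim M-r=3(d-r).
\]
For $W$ this follows by splitting an isotropy representation into characters, and it forces $r=2$, $d=3$. For $X$ it is Borel's formula. There $d$ is $0$ or $2$, so $d=2$ and $r=1$.

(ii) Let $p=3$ or $5$, and let $t\in D_p$ be an involution. The compact manifold $W^{C_p}$ is $\R$--acyclic, so $t$ has a fixed point in it by the Lefschetz theorem.

Now let $M=X$, put $E=X\setminus X^{C_p}$, and suppose that $t$ acts freely on $X^{C_p}$. If $X^{C_p}$ is a $2$--sphere, then $E$ is a homology circle on which $t$ has fixed set $S^2$, contrary to Smith theory. Otherwise $X^{C_p}$ consists of two points, exchanged by $t$. Then $E$ has the homology of $S^3$, and $t$ acts on $H^3(E;\Z)$ by $-1$. As $C_p$ acts freely on $E$, the transgression $H^3(E;\Z)\to H^4(C_p;\Z)=\Z/p$ is onto. It commutes with $t$, which acts trivially on the target. This is impossible for odd $p$.
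\end{proof}

\subsection{The main step}
The group $A_4/D_2\cong C_3$ acts on the disk or circle $M^{D_2}$, either trivially or by a rotation. The first alternative is the one which occurs in $\Sigma_0\times D^2$.

\begin{theorem}\label{thm:main}
If $A_4$ fixes $M^{D_2}$ pointwise, then $A_5$ has a fixed point in $M$.
\end{theorem}

\begin{proof}
Suppose that $M^{A_5}$ is empty. We construct a tame subset $Y$ and apply Proposition \ref{prop:second} to its complement.

\smallskip
\emph{Step 1: a piece of the fixed set of $C_3$.}
Put $\Delta=M^{D_2}=M^{A_4}$ and $B=M^{C_3}$. At a point of $\Delta$ the isotropy representation of $A_4$ is $V_3\oplus\R^{\dim\Delta}$, so $\Delta$ has codimension one in $B$. If $M=W$, then $\Delta$ is a properly embedded disk in an $\R$--acyclic $3$--manifold with boundary $S^2$, by Lemma \ref{lem:smith}. If $M=X$, it is a circle in a $2$--sphere. In both cases $H^1(B)=0$, so $\Delta$ cuts $B$ into two compact connected pieces. Each piece is $\R$--acyclic, by Mayer--Vietoris, and meets $X$ in a $2$--disk.

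An involution $s\in D_3$ preserves $B$. The sets $\Delta$ and $s\Delta$ are disjoint, because $A_4$ and $sA_4s^{-1}$ generate $A_5$. Let $B'$ be the piece which does not contain $s\Delta$. Then $sB'$ is the side of $s\Delta$ which does not contain $\Delta$. Since $B'$ is connected, contains $\Delta$ and misses $s\Delta$, we have
\[
B'\cap sB'=\emptyset .
\]
It now follows from the list \eqref{eq:over} that the isotropy group is exactly $A_4$ at points of $\Delta$, and exactly $C_3$ at points of $B'\setminus\Delta$.

\smallskip
\emph{Step 2: the set $Y$.}
Let $Y=A_5\cdot B'$, and suppose that $x$ and $gx$ both lie in $B'$. If $x\in\Delta$, then $gx\in\Delta$ and $g$ normalizes $A_4$, so $g\in A_4$. If $x\notin\Delta$, then $g$ normalizes $C_3$, and $g\in C_3$ because $B'\cap sB'=\emptyset$. Thus $Y$ is the disjoint union of five translates of
\[
Y_0=A_4\cdot B',
\]
and $Y_0$ consists of four copies of $B'$ glued along $\Delta$.

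The set $Y$ is tame. Along $B'\setminus\Delta$ it is a locally flat submanifold of codimension two. Along $\Delta$ it is the product of $\Delta$ with the four rays in $V_3$ through the vertices of a regular tetrahedron.

Put $U=M\setminus Y$. In a linear chart at an interior point of $\Delta$, the unit sphere of $V_3$ meets $U$ in an $A_4$--invariant four-times punctured sphere $\Sigma$. Let $\mu\subset\Sigma$ be a $C_3$--invariant circle around one of the punctures. Since $B'\setminus\Delta$ is connected, every meridian of $Y$ is freely homotopic in $U$ to a translate of $\mu^{\pm1}$. By Lemma \ref{lem:tame}, $\pi_1(U)$ is finitely generated, and killing the translates of $\mu$ gives $\pi_1(M)$. In particular these translates span $H_1(U)$.

\smallskip
\emph{Step 3: the homology of $U$.}
We claim that
\[
H_j(U)\cong H^{3-j}(Y\cap X),\qquad j=1,2 .
\]
For $M=X$ this is Alexander duality. For $M=W$, duality gives
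\[
H_j(U)\cong H_{j+1}(W,U)\cong H^{4-j}(Y,Y\cap X),
\]
and the claim follows because the components of $Y$ are $\R$--acyclic.

Now $Y_0\cap X$ is a union of four $2$--disks with a common boundary, so it is homotopy equivalent to a wedge of three $2$--spheres. Hence $H_2(U)=0$ and $\dim H_1(U)=15$. As a representation of $A_4$, the space $H_1(\Sigma)$ is the permutation representation on the four punctures modulo the constants, which is $V_3$. The map $\Ind_{A_4}^{A_5}H_1(\Sigma)\to H_1(U)$ is onto by Step 2, and so is an isomorphism. By Frobenius reciprocity,
\[
\Hom_{A_5}(H_1(U),V_3)\cong\Hom_{A_4}(V_3,V_3)=\R .
\]

\smallskip
\emph{Step 4: conclusion.}
By Lemma \ref{lem:dihedral}, $D_5$ has a fixed point. It lies in $U$, since the isotropy groups on $Y$ have order $3$ or $12$. Proposition \ref{prop:second}, with $k=3$ and $l=5$, now gives a non-trivial homomorphism $\pi_1(U)\to SU(2)$ which factors through $\pi_1(M)$. This contradicts $(*)$.
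\end{proof}

\subsection{Simple groups acting on $W$}

\begin{proposition}\label{prop:A5}
Let $A_5$ act on $W$, and assume $(*)$. Then $W^{A_5}$ is a small disk. More precisely, one of the following holds:
\begin{enumerate}
\item $W^{C_3}$ is an arc, and $W^{A_5}=W^{A_4}$ is a single point;
\item $W^{C_3}$ is $3$--dimensional, and $W^{A_5}=W^P$ for $P=D_2$ or $P=C_5$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $C_3$ rotates the disk $W^{D_2}$. Then $W^{A_4}$ is a single point $w$, at which the isotropy representation of $A_4$ is the sum of $V_3$ and a plane rotated by $C_3$. So $W^{C_3}$ is an arc through $w$.

The group $D_3$ acts on this arc. If $s$ reflected it, the isotropy representation of $D_3$ at the centre would be the sum of the sign representation and two copies of the $2$--dimensional irreducible representation. Then $s$ would reverse the orientation of $W$. So $D_3$ fixes the arc pointwise, and $w$ is fixed by $\langle A_4,D_3\rangle=A_5$. This is case (i).

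Otherwise $A_4$ fixes $W^{D_2}$ pointwise, $W^{C_3}$ is $3$--dimensional, and $W^{A_5}\neq\emptyset$ by Theorem \ref{thm:main}. We consult the table in Section 1. If $W^{C_5}$ is $3$--dimensional, the isotropy representation at every fixed point is $V_3\oplus\R^2$ or $V_3'\oplus\R^2$. Then $W^{A_5}$ is open and closed in the disk $W^{D_2}$. If $W^{C_5}$ is an arc, the isotropy representation is always $V_4\oplus\R$, and $W^{A_5}$ is open and closed in $W^{C_5}$.
\end{proof}

\begin{corollary}\label{cor:A6}
Let $A_6$ act on $W$, and assume $(*)$. Then $W^{A_6}$ is a single point.
\end{corollary}

\begin{proof}
A subgroup $C_3\times C_3$ has a fixed point, where the isotropy representation is the sum of a line and two non-trivial planes. At most two of its four subgroups of order three act trivially on one of these planes. So some subgroup $C$ of order three has a one-dimensional fixed set.

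After applying an automorphism of $A_6$, we may assume that $C$ is generated by a $3$--cycle and that $C\subset A_4\subset A_5\subset A_6$ are the standard inclusions. By Proposition \ref{prop:A5}, $W^{A_4}=W^{A_5}$ is a single point. This point is also fixed by $(12)(56)$, which normalizes $A_4$. Since $A_5$ is maximal, it is fixed by $A_6$.
\end{proof}

\section{Normal subgroups and the proofs of Theorems A and B}

Multiplying by a cube with trivial action, we may assume that the manifold in Theorem B has dimension five. We may also factor out the kernel of the action. So let a compact Lie group $G$ act on $W$, and assume $(*)$. We must find a fixed point. It is enough to find a $G$--invariant small disk, such as the fixed set of a suitable normal subgroup.

\subsection{Finite groups}

\begin{proposition}\label{prop:finite}
If $G$ is finite, then $W^G\neq\emptyset$.
\end{proposition}

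\begin{proof}
If no non-trivial element preserves the orientation, then $|G|\leq2$ and Smith theory applies. Otherwise choose a minimal normal subgroup $N$ of $G$ which preserves the orientation.

Suppose that $N$ is a product of non-abelian simple groups, and let $S$ be one of the factors. By Theorem \ref{thm:simple}, applied to $\partial W$, the group $S$ is $A_5$ or $A_6$. So $W^S$ is a small disk, by Proposition \ref{prop:A5} and Corollary \ref{cor:A6}. The other factors preserve this disk and must act trivially on it. Hence $W^N=W^S$, and we are done.

Otherwise $N$ is a $p$--group. By Lemma \ref{lem:smith} we may assume that $B=W^N$ is an orientable $\R$--acyclic $3$--manifold with boundary $S^2$. Let $K$ be the kernel of the action of $G$ on $B$. The group $\bar G=G/K$ acts effectively on $\partial B$, so we may regard it as a subgroup of $O(3)$. Put $\bar G^+=\bar G\cap SO(3)$. There are three cases.

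\smallskip
\emph{Case 1: $\bar G^+$ is trivial.} Then $|\bar G|\leq2$, and the Lefschetz theorem gives a fixed point in $B$.

\smallskip
\emph{Case 2: $\bar G^+$ is non-trivial, and cyclic or dihedral.} Then it contains a non-trivial cyclic subgroup $R$ which is normal in $\bar G$. (If $\bar G^+=D_2$, use the fact that $\bar G$ is a $2$--group.) The fixed set $B^R$ is a compact $1$--manifold with exactly two boundary points. It therefore has exactly one component which is an arc, and this arc is $G$--invariant.

\smallskip
\emph{Case 3: $\bar G^+$ is $A_4$, $S_4$ or $A_5$.} Let $L$ be the normal subgroup $D_2$ of $\bar G^+$ in the first two cases, and let $L=A_5$ in the third. Then $L$ is normal in $\bar G$ and lies in the image of the commutator subgroup $G'$.

The group $K\cap G'$ acts faithfully on a normal plane to $B$, preserving its orientation. So it is cyclic. It is also normal in $G$ and has abelian automorphism group, so $G'$ centralizes it. The preimage $H$ of $L$ in $G'$ is therefore a central extension of $L$. It is normal in $G$ and preserves the orientation of $W$.

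If $L=D_2$, then $H$ is nilpotent. Its Sylow $2$--subgroup is normal in $G$ and is not cyclic, so its fixed set is a small disk by Lemma \ref{lem:smith}(i).

If $L=A_5$, then the commutator subgroup $H'$ is a perfect central extension of $A_5$, so it is $A_5$ or $\hA$. In the second case the central involution lies in $K$ and fixes the $3$--manifold $B$. Since $Q_8\subset\hA$, this contradicts Lemma \ref{lem:smith}(ii). So $H'\cong A_5$ is a normal subgroup of $G$, and its fixed set is a small disk by Proposition \ref{prop:A5}.
\end{proof}

\subsection{Groups of positive dimension}

\begin{lemma}\label{lem:torus}
If the identity component $G_0$ is a torus, then $W^G\neq\emptyset$.
\end{lemma}

\begin{proof}
The class of the extension $G_0\to G\to G/G_0$ has finite order, and $G_0$ is divisible. So the class comes from a finite subgroup of $G_0$, and $G=G_0\Gamma$ for a finite subgroup $\Gamma$. Let $\Gamma_j$ be generated by $\Gamma$ and the elements of $G_0$ of order dividing $j!$. These finite groups form an increasing sequence with dense union. Their fixed sets are non-empty by Proposition \ref{prop:finite}, and so have a common point by compactness.
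\end{proof}

\begin{lemma}\label{lem:lie}
Let $S$ be a compact connected Lie group with simple Lie algebra, acting on $W$. Then $W^S$ is a small disk.
\end{lemma}

\begin{proof}
If $S=SU(2)$, the fixed set of its centre is an arc by Lemma \ref{lem:smith}(ii), and $S$ acts trivially on this arc.

If $S=SO(3)$, apply Proposition \ref{prop:A5} to the maximal closed subgroup $A_5$. In case (i), the point $W^{A_4}$ is fixed both by $A_5$ and by the normalizer $S_4$ of $A_4$, hence by $S$. In case (ii), choose a subgroup $O(2)$ containing $P$. It has a fixed point by Lemma \ref{lem:torus}. This point lies in $W^P=W^{A_5}$, so it is fixed by $S$. The irreducible $5$--dimensional representation of $S$ restricts to $V_5$, which does not occur in case (ii). So the isotropy representation at each point of $W^S$ is $\R^3\oplus\R^2$, and $W^S$ is open and closed in the disk $W^{D_2}$.

If $S$ has rank at least two, then either it contains a closed subgroup $S'$ locally isomorphic to $SU(3)$, or $S'=S$ is locally isomorphic to $SO(5)$. The adjoint group of $S'$, namely $PU(3)$ or $SO(5)$, contains a copy of $A_6$ acting irreducibly on the Lie algebra. (These are the representations of $A_6$ of degrees $8$ and $10$.) Its preimage in $S'$ fixes a point $w$, by Proposition \ref{prop:finite}.

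Since $\dim S'>5$, the isotropy group of $w$ in $S'$ has a non-zero Lie algebra. By irreducibility, $S'$ fixes $w$, and so embeds in $SO(5)$. This excludes $SU(3)$ and leaves $S=SO(5)$. Then $W^S$ is a non-empty subset of $W^{A_6}$, which is a point by Corollary \ref{cor:A6}.
\end{proof}

\begin{proof}[The proof of Theorem B]
By Lemma \ref{lem:torus} we may assume that the normal subgroup $N=[G_0,G_0]$ is non-trivial. Let $S$ be one of its simple factors. By Lemma \ref{lem:lie}, $W^S$ is a small disk, and the other factors act trivially on it. So $W^N=W^S$ is a $G$--invariant small disk, and $G$ has a fixed point.
\end{proof}

\begin{proof}[The proof of Theorem A]
The first assertion is a special case of Theorem B. For $n\geq6$, take the product of the fixed-point-free smooth action of $A_5$ on $D^6$ given by \cite{Mo,BM} with the trivial action on $D^{n-6}$.
\end{proof}

\section{Linear models on the $4$--sphere and the proof of Theorem C}

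Now let $X$ be a homotopy $4$--sphere, so that $(*)$ holds. We use the theorem of De Michelis \cite{De} that a finite group acting locally linearly on $X$, preserving the orientation, cannot have exactly one fixed point.

\begin{lemma}\label{lem:S4}
Let $A_5$ act on $X$, with $X^{A_4}\neq\emptyset$. Then $X^{C_3}$ is a $2$--sphere, and $X^{A_5}$ is a non-empty sphere of dimension at most one, equal to $X^{D_2}$ or to $X^{C_5}$.
\end{lemma}

\begin{proof}
The group $C_3$ has a fixed point on the circle $X^{D_2}$, so it acts trivially there. By Theorem \ref{thm:main}, $A_5$ has a fixed point. The isotropy representation at any such point is $V_3\oplus\R$, $V_3'\oplus\R$ or $V_4$, so $X^{C_3}$ is a $2$--sphere. If $X^{C_5}$ is a $2$--sphere, then $V_4$ does not occur, and $X^{A_5}$ is open and closed in $X^{D_2}$. Otherwise $X^{C_5}$ consists of two points, and both are fixed by $A_5$ by \cite{De}.
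\end{proof}

\begin{proof}[The proof of Theorem C(i)]
We show that $X^G$ is a non-empty sphere whenever $G\neq1$ satisfies the hypothesis.

Suppose first that $G$ has a normal $p$--subgroup $P\neq1$. Then $X^P$ is a non-empty sphere of dimension at most two, on which $G$ acts through a group $\bar G\subset O(3)$. It is enough to show that $\bar G$ has a fixed point. If it has none, then some solvable subgroup $\bar H$ has none: take $\bar H=\bar G$ if $\bar G$ is solvable, and $\bar H=D_2\subset A_5$ otherwise. Let $H\subset G$ be minimal among the subgroups mapping onto $\bar H$. The kernel of $H\to\bar H$ lies in the Frattini subgroup of $H$, so $H$ is solvable. Then $HP$ is a solvable subgroup without fixed points, a contradiction.

Otherwise $G$ has a minimal normal subgroup $N$ which is a product of non-abelian simple groups. Let $S$ be a factor, so that $S$ is $A_5$ or $A_6$ by Theorem \ref{thm:simple}. If $S=A_6$, then every subgroup of order three lies in a copy of $A_5$, and so fixes a $2$--sphere by Lemma \ref{lem:S4}. This is impossible at a fixed point of $C_3\times C_3$, as in the proof of Corollary \ref{cor:A6}.

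So $S=A_5$. By Lemma \ref{lem:S4}, $X^S$ is the fixed set of a Sylow $p$--subgroup of $S$, for $p=2$ or $5$, and the other factors act trivially on it. Hence $X^N=X^P$ for a Sylow $p$--subgroup $P$ of $N$. The Frattini argument gives $G=N\cdot N_G(P)$, so $X^G=X^{N_G(P)}$. The previous case applies to $N_G(P)$.

Thus the fixed sets of all non-trivial subgroups are spheres. Let $V$ be the isotropy representation at a point of $X^G$. Collapsing the complement of a linear chart gives an equivariant map $X\to S(V\oplus\R)$ which is a homotopy equivalence on every fixed set. By the equivariant Whitehead theorem it is an equivariant homotopy equivalence.
\end{proof}

\begin{proof}[The proof of Theorem C(ii)]
If $X^{A_4}\neq\emptyset$, the result follows from Lemma \ref{lem:S4} and part (i). So assume that $X^{A_4}=\emptyset$, in which case $C_3$ rotates the circle $\Delta=X^{D_2}$ freely. We compare the action with the unit sphere of $V_5$. By Lemma \ref{lem:dihedral} and the table in Section 1, it is enough to show that $X^{C_3}$ and $X^{C_5}$ each consist of two points.

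Suppose that $X^{C_3}$ is a $2$--sphere. Then $C_3$ acts freely on the homology circle $E=X\setminus X^{C_3}$, so the transgression $H^1(E;\Z)\to H^2(C_3;\Z)$ is non-zero. By naturality it factors through $H^1(\Delta;\Z)$, so $\Delta$ is not null-homologous in $E$. On the other hand, $\Delta$ bounds a disk in the $2$--sphere fixed by an involution $t\in D_2$. This disk lies in $E$, because $t$ and $C_3$ generate $A_4$. We have a contradiction.

Suppose that $X^{C_5}$ is a $2$--sphere. Its six translates are disjoint, since any two Sylow $5$--subgroups generate $A_5$. Let $Y$ be their union, let $U=X\setminus Y$, and let $\mu$ be a $C_5$--invariant meridian. By Alexander duality, $H_2(U)=0$ and the six meridians form a basis of $H_1(U)$. An involution in $D_5$ inverts $C_5$, so it reverses the class of $\mu$. Thus
\[
H_1(U)\cong\Ind_{D_5}^{A_5}(\varepsilon),
\]
where $\varepsilon$ is the non-trivial character of $D_5$. As $\varepsilon$ occurs once in $V_3$, we have $\dim\Hom_{A_5}(H_1(U),V_3)=1$. The group $D_3$ has a fixed point by Lemma \ref{lem:dihedral}, and this point lies in $U$, since $D_3$ and any subgroup of order five generate $A_5$. Proposition \ref{prop:second}, with $k=5$ and $l=3$, and Lemma \ref{lem:tame} now give a non-trivial homomorphism $\pi_1(X)\to SU(2)$. This is absurd, and the proof is complete.
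\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} A. Bak and M. Morimoto, \emph{The dimension of spheres with smooth one fixed point actions}, Forum Math. 17 (2005), 199--216.

\bibitem{Ba} D. Baraglia, \emph{Weights of finite cyclic actions on definite $4$--manifolds}, arXiv:2609.14328.

\bibitem{BG} I. Belegradek and M. Ghomi, \emph{Centers of disks in Riemannian manifolds}, arXiv:1706.08135.

\bibitem{BLP} M. Boileau, B. Leeb and J. Porti, \emph{Geometrization of $3$--dimensional orbifolds}, Ann. of Math. 162 (2005), 195--290.

\bibitem{Br} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{BKS} N. P. Buchdahl, S. Kwasik and R. Schultz, \emph{One fixed point actions on low-dimensional spheres}, Invent. Math. 102 (1990), 633--662.

\bibitem{De} S. De Michelis, \emph{The fixed point set of a finite group action on a homology four sphere}, Enseign. Math. 35 (1989), 107--116.

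\bibitem{Ed} A. L. Edmonds, \emph{A survey of group actions on $4$--manifolds}, arXiv:0907.0454.

\bibitem{FR} E. E. Floyd and R. W. Richardson, \emph{An action of a finite group on an $n$--cell without stationary points}, Bull. Amer. Math. Soc. 65 (1959), 73--76.

\bibitem{GR} M. Gerstenhaber and O. S. Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. USA 48 (1962), 1531--1533.

\bibitem{GMZ} A. Guazzi, M. Mecchia and B. Zimmermann, \emph{On finite groups acting on acyclic low-dimensional manifolds}, arXiv:0808.0999.

\bibitem{HL} I. Hambleton and R. Lee, \emph{Smooth group actions on definite $4$--manifolds and moduli spaces}, Duke Math. J. 78 (1995), 715--732.

\bibitem{HT} I. Hambleton and M. Tanase, \emph{Permutations, isotropy and smooth cyclic group actions on definite $4$--manifolds}, Geom. Topol. 8 (2004), 475--509.

\bibitem{Ko} B. Kolev, \emph{Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere}, Enseign. Math. 52 (2006), 193--214.

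\bibitem{MZ} M. Mecchia and B. Zimmermann, \emph{On finite simple and nonsolvable groups acting on homology $4$--spheres}, Topology Appl. 153 (2006), 2933--2942.

\bibitem{Mo} M. Morimoto, \emph{On one fixed point actions on spheres}, Proc. Japan Acad. Ser. A 63 (1987), 95--97.

\bibitem{NR} A. Nijenhuis and R. W. Richardson, \emph{Deformations of homomorphisms of Lie groups and Lie algebras}, Bull. Amer. Math. Soc. 73 (1967), 175--179.

\bibitem{Ol} R. Oliver, \emph{Fixed-point sets of group actions on finite acyclic complexes}, Comment. Math. Helv. 50 (1975), 155--177.

\bibitem{PS} K. I. Piterman and I. Sadofschi Costa, \emph{Group actions on contractible $2$--complexes II}, arXiv:2102.11459.

\bibitem{SC1} I. Sadofschi Costa, \emph{Group actions of $A_5$ on contractible $2$--complexes}, arXiv:2009.01755.

\bibitem{SC2} I. Sadofschi Costa, \emph{Group actions on contractible $2$--complexes I}, arXiv:2102.11458.

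\end{thebibliography}

\end{document}
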